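# The Jerison–Kenig theorem for the fractional Laplacian: exact Sobolev regularity on Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every bounded Lipschitz domain Ω we characterize the pairs $(t,p)$ for which $(-\Delta)^s:\widetilde H^{t,p}(\Omega)\to H^{t-2s,p}(\Omega)$ is an isomorphism. For all $p$ in a neighbourhood of $2$ the range is exactly $s-1+1/p<t<s+1/p$, as on smooth domains. We also prove the endpoint Besov estimate. The $L^q\to W^{t,p}$ estimates of Ma and Yang follow in a strictly larger range, under a condition that is also necessary on the critical line. The main new tool is that the $s$-th power of a nonnegative subharmonic function is $s$-subharmonic.

## 1. Introduction

Let $n\ge2$, $0<s<1$ and $L=(-\Delta)^s$. Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain, scaled to have diameter $1$, and put $\delta=\operatorname{dist}(\cdot,\partial\Omega)$. We study
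$$Lu=f\ \text{ in }\Omega,\qquad u=0\ \text{ in }\mathbb R^n\setminus\Omega .$$
We write $G$ for the Green function and the Green operator, both extended by zero.

The Bessel potential and Besov spaces on $\mathbb R^n$ are $H^{t,p}$ and $B^t_{p,q}$. Thus $W^{t,p}$ is $H^{t,p}$ for integer $t$ and $B^t_{p,p}$ otherwise. For such a space $V$, let $V(\Omega)$ be the space of restrictions to Ω, and let $\widetilde V(\Omega)$ be the subspace of elements supported in $\overline\Omega$.

### 1.1. Previous results

For the Laplacian on Lipschitz domains, the sharp range of well-posedness was found by Jerison and Kenig [JK]. For $L$ on smooth domains, $L:\widetilde H^{t,p}(\Omega)\to H^{t-2s,p}(\Omega)$ is an isomorphism when
$$s-1+\tfrac1p<t<s+\tfrac1p; \tag{1}$$
see Grubb [Gr]. Abels–Grubb [AG] and Dong–Ryu [DR] treat $C^{1,\alpha}$ domains, the latter in weighted spaces. On general Lipschitz domains, the best results known to us are the following.

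* **The case $p=2$.** Borthagaray and Nochetto [BN] proved that $G:B^{1/2-s}_{2,1}(\Omega)\to B^{s+1/2}_{2,\infty}$. Colombo, Fernández-Real and Ros-Oton [CFR] proved a square estimate for the Green function on level sets of $\delta$. They deduced that $G:H^{t-2s,2}(\Omega)\to H^{t,2}$ for $s\le t<\min\{2s,s+\frac12\}$.

* **General $p$.** Ma and Yang [MY, Theorem 1.5] proved that $G:L^q(\Omega)\to W^{t,p}$ when $1<p,q<\infty$, $\frac1p\ge\frac1q-\frac{2s-t}n$, and
$$s\le t<\min\{2s,s+\tfrac12\},\qquad p<\frac{1+2(s-\beta)}{t-\beta}. \tag{2}$$
Here $\beta\in(0,s)$ is a boundary decay exponent of Ω. They also gave counterexamples showing that the part of (2) common to all Lipschitz domains cannot be extended to larger $p$.

### 1.2. New results

Fix $x_0\in\Omega$ and put
$$g=\min\{G(\cdot,x_0),1\},\qquad m(x,r)=\sup_{B(x,r)}g,\qquad \Sigma_h(\xi,r)=\{x\in\Omega\cap B(\xi,r):\delta(x)<h\}.$$
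We say that $S(p,a)$ holds if
$$\|g\|_{L^p(\Sigma_h(\xi,r))}\le C\,r^{n/p}(h/r)^a\,m(\xi,r)\qquad(\xi\in\partial\Omega,\ 0<h\le r\le1).$$
Define
$$\tau(p)=\tau_\Omega(p)=\sup\{a: S(p,a)\text{ holds}\}.$$
A *decay exponent* is a number $\beta\in(0,s]$ for which $S(\infty,\beta)$ holds. The number $\beta$ in (2) is one.

**Theorem 1 (exact range).** Let $1<p<\infty$ and $t\in\mathbb R$, and let $V^t$ denote either the scale $H^{t,p}$ or the scale $B^t_{p,p}$. Then $L:\widetilde V^t(\Omega)\to V^{t-2s}(\Omega)$ is an isomorphism if and only if
$$2s-\tau(p')<t<\tau(p). \tag{3}$$
Under (3) it is also an isomorphism for $V^t=B^t_{p,q}$, $1\le q\le\infty$. The inverses are mutually consistent and agree with $G$ on data in $L^p(\Omega)$.

**Theorem 2 (the exponent).** There is $p_\Omega>2$ such that, for $1\le p\le p_\Omega$,
$$\|g\|_{L^p(\Sigma_h(\xi,r))}\approx r^{n/p}(h/r)^{s+1/p}\,m(\xi,r)\qquad(\xi\in\partial\Omega,\ 0<h\le r\le1). \tag{4}$$
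The lower bound holds for all $1\le p<\infty$. For all such $p$ and every decay exponent $\beta$,
$$\min\Big\{s+\frac1p,\ \beta+\frac{1+p_\Omega(s-\beta)}p\Big\}\le\tau(p)\le s+\frac1p. \tag{5}$$
In particular $\tau(p)=s+1/p$ for $p\le p_\Omega$, and (3) coincides with (1) for $p_\Omega'\le p\le p_\Omega$.

**Theorem 3 (endpoint).** Let $1<p\le p_\Omega$, or let Ω be convex and $1<p<\infty$. Then
$$G:B^{1/p-s}_{p,1}(\Omega)\to B^{s+1/p}_{p,\infty}$$
is bounded. On every bounded Lipschitz domain, $G1\notin B^{s+1/p}_{p,q}$ for $1<p<\infty$ and $1\le q<\infty$.

**Corollary 4 (Lebesgue data).** Let $1<p,q<\infty$, $0<t\le2s$ and $\frac1p\ge\frac1q-\frac{2s-t}n$. If $t<\tau(p)$, then $G$ maps $L^q(\Omega)$ boundedly into $H^{t,p}$, and also into $B^t_{p,p}$ when $t<2s$. If $\frac1p=\frac1q-\frac{2s-t}n$, then $t<\tau(p)$ is necessary for either bound.

By (5), the condition $t<\tau(p)$ holds whenever
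$$(t-s)p<1\quad\text{and}\quad(t-\beta)p<1+p_\Omega(s-\beta).$$
Since $p_\Omega>2$, this range of $p$ is strictly larger than (2), on every domain and for every $t$ allowed in (2). The restrictions $t\ge s$ and $t<s+\frac12$ are removed. Theorem 1 also removes the restriction $t<2s$ and allows distributional data.

For example, if $s\ge\frac12$, then on every Lipschitz domain the Calderón–Zygmund estimate $\|Gf\|_{H^{2s,p}}\le C\|f\|_{L^p}$ holds if and only if $p<1/s$.

Put $\beta_*=(s-\frac12)_+$ if $n=2$ and $\beta_*=0$ if $n\ge3$. Let
$$\tau_*(p)=\beta_*+\frac{2s+1-2\beta_*}{p}.$$

**Corollary 5.** Let $V^t$ be $H^{t,p}$ or $B^t_{p,p}$, with $1<p<\infty$.

(a) If Ω is $C^1$ or convex, the map in Theorem 1 is an isomorphism if and only if (1) holds.

(b) The map is an isomorphism on every bounded Lipschitz domain in $\mathbb R^n$ if and only if (1) holds and, in addition, $t\le\tau_*(p)$ when $p>2$, and $t\ge2s-\tau_*(p')$ when $p<2$.

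Setting $s=1$ formally in (b) gives the Jerison–Kenig region. The necessity in (b) uses the counterexamples of [MY].

The square estimate of [CFR] is the case $p=2$ of (4). To pass beyond $2$ we need a reverse Hölder inequality for $g/\delta^s$ on surfaces parallel to the boundary, and hence a lower bound for its first moment. For $s=1$ that moment is comparable to harmonic measure, by Green's formula. For $s<1$ this argument is unavailable, and we use the following result instead.

**Theorem 6.** Let $u\ge0$ be continuous and subharmonic on $\mathbb R^n$, with $u(x)\le C(1+|x|)^\gamma$ for some $0\le\gamma<2$. Then $(-\Delta)^s(u^s)\le0$ in $\mathcal D'(\mathbb R^n)$.

## 2. Standard tools

Implicit constants may depend on $n,s,\Omega,x_0$ and the exponents, but not on points or scales. Fix $\kappa>0$ and points $A_{\xi,r}$ with
$$B(A_{\xi,r},2\kappa r)\subset\Omega\cap B(\xi,r)\qquad(\xi\in\partial\Omega,\ r\le1).$$

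**(G1) Harnack and Carleson estimates** [B]. For $x\in\overline\Omega$ we have $m(x,2r)\lesssim m(x,r)$. Moreover $g(A)\approx m(x,r)$ whenever $A\in\Omega$ and $|A-x|\lesssim r\lesssim\delta(A)$. By covering, it therefore suffices to prove $S(p,a)$ or (4) for small $r$. They then hold for $h\lesssim r\lesssim1$.

**(G2) Boundary Harnack principle** [B]. Let $\xi\in\partial\Omega$ and let $r$ be small. Suppose $v\ge0$ on $\mathbb R^n$ is continuous in $B(\xi,2r)$, is $s$-harmonic in $\Omega\cap B(\xi,2r)$, and vanishes in $B(\xi,2r)\setminus\Omega$. Then
$$v\approx v(A_{\xi,r})\,g/m(\xi,r)\quad\text{in }\Omega\cap B(\xi,r).$$

**(G3) Green function estimate** (Jakubowski [J], rewritten using (G1)). With $\rho=\max\{\delta(x),\delta(y),|x-y|\}$,
$$G(x,y)\approx|x-y|^{2s-n}\,\frac{g(x)g(y)}{m(x,\rho)^2}.$$

**(G4) Interior estimates.** If $v\ge0$ on $\mathbb R^n$ is $s$-harmonic in $B(x,r)$, then $|\partial^\alpha v(x)|\le C_\alpha r^{-|\alpha|}v(x)$. This follows by differentiating the Poisson kernel of a ball. If $I(x)=c_{n,s}|x|^{2s-n}$ is the fundamental solution, then $I(\cdot-y)-G(\cdot,y)$ is nonnegative on $\mathbb R^n$ and $s$-harmonic in Ω.

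**(G5) Cones** [BB, Mi]. A circular cone of half-opening $\theta\in(0,\pi)$ carries a positive $s$-harmonic function $M$ that is continuous, vanishes outside the cone, and is homogeneous of degree $\beta(\theta)$. The function $\beta(\theta)$ is continuous and strictly decreasing, with $\beta(\pi/2)=s$ and $\beta(\pi^-)=\beta_*$.

Suppose that, for fixed $r_1>0$ and $\theta\ge\pi/2$, each set $\Omega\cap B(\xi,r_1)$ lies in such a cone with vertex $\xi$. Then $\beta(\theta)$ is a decay exponent. To see this, let $v$ be $s$-harmonic in $\Omega\cap B(\xi,2r)$, zero in the rest of that ball, and equal to $M$ outside the ball. Then $v\le M$, and the Poisson formula gives $v(A_{\xi,r})\gtrsim r^{\beta(\theta)}$. By (G2),
$$g(x)\lesssim(|x-\xi|/r)^{\beta(\theta)}m(\xi,r)\qquad(x\in\Omega\cap B(\xi,r)).$$
Now take $\xi$ nearest to $x$ and use (G1).

Consequently every Lipschitz domain has a decay exponent $\beta>\beta_*$. For $C^1$ domains every $\beta\in(0,s)$ is a decay exponent, and for convex domains so is $\beta=s$.

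## 3. Proof of Theorem 6

The proof doubles the variables and tests with a reflection. It is in the spirit of Caffarelli's variable-radius sup-convolutions [Ca].

After mollifying and adding a small constant, we may assume that $u$ is smooth and positive. Write $X=(x,y)\in\mathbb R^n\times[0,\infty)$ and $\mathcal A=\Delta_X+\frac{1-2s}y\partial_y$. The Caffarelli–Silvestre extension [CS],
$$P[f](x,y)=c\int f(x+y\zeta)(1+|\zeta|^2)^{-\frac n2-s}\,d\zeta,\qquad P[1]=1,$$
satisfies $\mathcal AP[f]=0$ for $y>0$. We claim that
$$\frac{u(x+y\zeta)^s}{(1+|\zeta|^2)^s}\le P[u^s](x,y)\qquad\text{for all }x,y,\zeta. \tag{6}$$

**Step 1: a maximum point.** Fix $\gamma'\in(\gamma,2)$ and let $T=P[(1+|\cdot|)^{\gamma's}]+y^s$. Then
$$T\gtrsim(1+|X|)^{\gamma's},\qquad \mathcal AT=-s^2y^{s-2}<0 .$$
The left side of (6) is at most $C(1+|X|)^{\gamma s}(1+|\zeta|)^{(\gamma-2)s}$, and (6) holds at $y=0$. Suppose (6) fails. Then, for small $\varepsilon>0$, the left side minus $P[u^s]+\varepsilon T$ attains a positive maximum at a point with $y>0$.

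Use the variable $z=x+y\zeta$, identified with $(z,0)\in\mathbb R^{n+1}$. The left side of (6) becomes $e^{s\phi}$, where
$$\phi(X,z)=\log u(z)+2\log y-\log|X-z|^2 .$$
Let $(X_0,z_0)$ be the maximum point, and from now on let $y$ be the height of $X_0$. After a rotation of $\mathbb R^n$,
$$X_0-z_0=Re,\qquad e=\lambda e_1+\mu e_{n+1},\qquad\lambda^2+\mu^2=1,\qquad\mu=y/R .$$
The condition $\nabla_z\phi=0$ gives $|\nabla\log u(z_0)|^2=4\lambda^2/R^2$. Since $\Delta u\ge0$,
$$\Delta\log u(z_0)\ge-4\lambda^2/R^2. \tag{7}$$

**Step 2: the test map.** Let $Z:\mathbb R^{n+1}\to\mathbb R^n$ be the affine map with
$$Z(X_0)=z_0,\qquad\nabla Z_1=e_1-2\lambda e,\qquad\nabla Z_i=e_i\quad(2\le i\le n).$$
These $n$ gradients are orthonormal. Hence $\Delta_X(\log u\circ Z)=(\Delta\log u)\circ Z$.

Put $\psi(X)=\phi(X,Z(X))$. Since $\nabla_z\phi(X_0,z_0)=0$, we have $\nabla\psi(X_0)=2e_{n+1}/y-2e/R$. With $Q=y^{-2}-R^{-2}$, this gives
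$$|\nabla\psi|^2=4Q,\qquad\partial_y\psi/y=2Q\qquad\text{at }X_0 .$$

The affine map $Y=X-Z(X)$ has $\nabla Y_1=2\lambda e$, $\nabla Y_{n+1}=e_{n+1}$, and $\nabla Y_i=0$ otherwise. Therefore, at $X_0$,
$$\Delta\log|Y|^2=\frac{2(4\lambda^2+1)-4|2\lambda^2e+\mu e_{n+1}|^2}{R^2}=-\frac{2+4\lambda^2}{R^2},$$
because $|2\lambda^2e+\mu e_{n+1}|^2=1+3\lambda^2$. Together with (7), this yields
$$\Delta\psi\ge-\frac{4\lambda^2}{R^2}-\frac2{y^2}+\frac{2+4\lambda^2}{R^2}=-2Q .$$
It follows that, at $X_0$,
$$\frac{\mathcal Ae^{s\psi}}{se^{s\psi}}=\Delta\psi+s|\nabla\psi|^2+(1-2s)\frac{\partial_y\psi}y\ge\big(-2+4s+2(1-2s)\big)Q=0 .$$
So $\mathcal A(e^{s\psi}-P[u^s]-\varepsilon T)>0$ at the interior maximum $X_0$. This contradiction proves (6).

**Step 3: conclusion.** Taking $\zeta=0$ in (6) gives $u^s\le P[u^s](\cdot,y)$. For $0\le\chi\in C_c^\infty(\mathbb R^n)$, symmetry of the kernel gives
$$0\le\int u^s\,\frac{P[\chi](\cdot,y)-\chi}{y^{2s}}=\frac c2\int u(x)^s\int\frac{\chi(x+z)+\chi(x-z)-2\chi(x)}{(|z|^2+y^2)^{n/2+s}}\,dz\,dx .$$
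The inner integral is $O((1+|x|)^{-n-2s})$, uniformly in $y$. As $y\to0$ it tends to a positive multiple of $-L\chi(x)$. Hence $\int u^sL\chi\le0$. ∎

## 4. Boundary moments

The first lemma follows from [CFR, Theorem 3.3]. We give a short proof by translations, in the manner of [S, BN].

**Lemma 7.** $S(2,s+\frac12)$ holds.

*Proof.* Let $r$ be small. Translate, rotate and rescale so that $\xi=0$, $r=1$, and Ω agrees in $B(0,10)$ with a Lipschitz epigraph $O=\{x_n>\varphi(x')\}$. Fix a nonzero smooth bump $f\ge0$, supported in a small ball in $O$ centred at $4e_n$ and depending only on the Lipschitz constant.

Let $v\in\dot H^s\subset L^{2n/(n-2s)}$ be the energy solution of $Lv=f$ in $O$ with $v=0$ off $O$. Then $\|v\|_{\dot H^s}\lesssim1$, and $v$ satisfies the hypotheses of (G2). Comparison with the solution in the small ball, followed by the Poisson formula around $A_{0,1}$, gives $v(A_{0,1})\gtrsim1$.

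The translate $v_h=v(\cdot-he_n)$ vanishes off $O$ and has the same norm as $v$. Hence
$$\|v-v_h\|_{\dot H^s}^2=2\int f(v-v_h)=2\int\big(f-f(\cdot+he_n)\big)v\lesssim h .$$
On the strip $U_h=\{0<x_n-\varphi(x')<h\}$ we have $v_h=0$ and $\int_{O^c}|x-y|^{-n-2s}dy\gtrsim h^{-2s}$. Restricting the Gagliardo integral of $v-v_h$ to $U_h\times O^c$ gives $\int_{U_h}v^2\lesssim h^{1+2s}$. Now apply (G2). ∎

Let Γ be the Green function of the classical Laplacian in Ω with pole $x_0$, extended by zero.

**Lemma 8.** For $\xi\in\partial\Omega$, small $r$, and $x\in\Omega\cap B(\xi,r)$,
$$\frac{g(x)}{m(\xi,r)}\gtrsim\Big(\frac{\Gamma(x)}{\Gamma(A_{\xi,r})}\Big)^s .$$

*Proof.* Let $N=\sup_{B(\xi,4r)}\Gamma$. By the classical Carleson estimate, $N\approx\Gamma(A_{\xi,r})$. Define
$$u=\max\Big\{\frac\Gamma N,\frac{|x-\xi|}r-2\Big\}\ \text{ in }B(\xi,4r),\qquad u=\frac{|x-\xi|}r-2\ \text{ outside }B(\xi,3r).$$
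The two definitions agree on the overlap. The function $u$ is nonnegative, continuous, subharmonic and of linear growth. It equals $\Gamma/N$ in $B(\xi,2r)$.

In $U=\Omega\cap B(\xi,2r)$ the function $u^s$ is smooth, so Theorem 6 gives $L(u^s)\le0$ pointwise there. Let $v$ be $s$-harmonic in $U$ with $v=u^s$ off $U$. It is continuous, since $U$ satisfies the exterior cone condition. The maximum principle gives $u^s\le v$.

Comparison with the $s$-harmonic function in $B(\xi,2r)$ with exterior data $(1+|x-\xi|/r)^s$ gives $v(A_{\xi,r})\lesssim1$. By (G2), $u^s\le v\lesssim g/m(\xi,r)$ in $\Omega\cap B(\xi,r)$. ∎

**Proof of Theorem 2.** Work in one of finitely many small charts, in which $\Omega=\{x_n>\varphi(x')\}$. All radii and heights below are small. Write $D(z,r)$ for balls in $\mathbb R^{n-1}$ and $\langle\cdot\rangle_D$ for averages. Set
$$w_h(z)=h^{-s}g(z,\varphi(z)+h).$$

By Dahlberg's theorem [D] (see also [K]), classical harmonic measure with pole $x_0$, projected to $\mathbb R^{n-1}$, has a density ω with
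$$\langle\omega^2\rangle_D^{1/2}\lesssim\langle\omega\rangle_D,\qquad\Gamma(z,\varphi(z)+h)\approx h\,\langle\omega\rangle_{D(z,h)}.$$
Interpolating $L^1$ between $L^s$ and $L^2$ by Hölder's inequality gives $\langle\omega^s\rangle_D\gtrsim\langle\omega\rangle_D^s$.

Let $D=D(z_0,r)$, $h\le r$ and $z\in D$. Apply Lemma 8 at a radius comparable to $r$. With the Harnack and Jensen inequalities, it gives
$$\frac{w_h(z)}{w_r(z_0)}\gtrsim\frac{\langle\omega\rangle_{D(z,h)}^s}{\langle\omega\rangle_D^s}\ge\frac{\langle\omega^s\rangle_{D(z,h)}}{\langle\omega\rangle_D^s}.$$
Average over $z\in D$, using $|D\cap D(z',h)|\gtrsim h^{n-1}$ for $z'\in D$. We obtain $\langle w_h\rangle_D\gtrsim w_r(z_0)$.

Lemma 7 and Harnack's inequality on the segments $h/2<x_n-\varphi(x')<h$ give $\langle w_h^2\rangle_D^{1/2}\lesssim w_r(z_0)$. Thus
$$\langle w_h\rangle_D\approx\langle w_h^2\rangle_D^{1/2}\approx w_r(z_0)\qquad(h\le r).$$
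On balls of radius at most $h$, the function $w_h$ is comparable to a constant, by Harnack's inequality. So $w_h$ satisfies the $L^2$ reverse Hölder inequality on *all* balls in the chart, uniformly in $h$.

Gehring's lemma [Ge] now gives $p_\Omega>2$, independent of $h$ and of the chart, such that
$$\langle w_h^p\rangle_D^{1/p}\approx w_r(z_0)\qquad(1\le p\le p_\Omega,\ h\le r).$$
The lower bound holds for every $p\ge1$. Raise this to the power $p$, multiply by $h^{sp}$, and integrate in the height. Using (G1), we obtain (4) and its lower bound for all $p$.

The lower bound implies $\tau(p)\le s+1/p$. For $p>p_\Omega$, write $g^p=g^{p-p_\Omega}g^{p_\Omega}$. Apply $S(\infty,\beta)$ to the first factor and (4) to the second. This proves (5). ∎

By Hölder's inequality, τ is a concave function of $1/p$, and so it is continuous on $(1,\infty)$. By (5), $\tau(p)\ge\min\{s+\frac1p,\frac{2s+1}p\}$. Hence
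$$\tau(p)>2s/p,\qquad\tau(p)+\tau(p')>2s. \tag{8}$$
In particular the interval (3) is never empty.

The next lemma will give the necessity statements. Fix a nonzero $\chi\in C_c^\infty(B(0,1))$ with $\chi\ge0$, and put $f_{\xi,r}=\chi((\cdot-A_{\xi,r})/(\kappa r))$.

**Lemma 9.** Let $t>0$. Suppose that $\|\delta^{-t}Gf_{\xi,r}\|_{L^p(\Omega)}\lesssim r^{n/p+2s-t}$ for all $\xi\in\partial\Omega$ and $r\le1$. Then $t<\tau(p)$.

*Proof.* By (G3), $Gf_{\xi,r}\gtrsim r^{2s}g/m(\xi,r)$ in $\Omega\cap B(\xi,r)$. Therefore
$$\int_{\Omega\cap B(\xi,r)}(g/\delta^t)^p\lesssim r^{n-tp}m(\xi,r)^p. \tag{9}$$
Fix $\xi$ and $r\le1/3$. For $h\le r$ set
$$E=\partial\Omega\cap B(\xi,2r),\qquad T_h=\{x\in\Omega:\operatorname{dist}(x,E)<h\},\qquad F(h)=\int_{T_h}(g/\delta^t)^p .$$
By (9) and (G1), $F(r)\lesssim r^{n-tp}m(\xi,r)^p$.

Let $\{\xi_i\}$ be a maximal $2h$-separated subset of $E$. The balls $B(\xi_i,3h)$ cover $T_h$. The balls $B(A_{\xi_i,h},\kappa h)$ are disjoint and lie in $T_h\setminus T_{\kappa h}$. By (9) and (G1),
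$$F(h)\lesssim\sum_ih^{n-tp}m(\xi_i,h)^p\lesssim F(h)-F(\kappa h).$$
Hence $F(\kappa h)\le\vartheta F(h)$ for a fixed $\vartheta<1$. Iterating, $F(h)\lesssim(h/r)^{\varepsilon p}F(r)$ for some $\varepsilon>0$. Since $\Sigma_h(\xi,r)\subset T_h$, we have $\int_{\Sigma_h(\xi,r)}g^p\le h^{tp}F(h)$. This proves $S(p,t+\varepsilon)$. ∎

## 5. Dyadic estimates for the Green operator

Fix $1<p<\infty$. For $j\ge0$ let $\Omega_j=\{x\in\Omega:2^{-j-1}\le\delta(x)<2^{-j}\}$. Choose nonnegative $\zeta_j\in C_c^\infty(\Omega)$ with
$$\sum_j\zeta_j=1\text{ in }\Omega,\qquad\operatorname{supp}\zeta_j\subset\bigcup_{|i-j|\le1}\Omega_i,\qquad|\partial^\alpha\zeta_j|\lesssim2^{j|\alpha|}.$$
Put $\zeta_j=0$ for $j<0$. The function $\tilde\zeta_j=\sum_{|i-j|\le2}\zeta_i$ equals $1$ on $\operatorname{supp}\zeta_j$. Define
$$\|v\|_{t,j}=\|(1-4^{-j}\Delta)^{t/2}v\|_{L^p},\qquad\|u\|_{\mathcal X^t}^p=\sum_{j\ge0}2^{jtp}\|\zeta_ju\|_{t,j}^p .$$
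Suppose $|i-j|$ is bounded. By rescaling, the norms $\|\cdot\|_{t,i}$ and $\|\cdot\|_{t,j}$ are then uniformly equivalent, and multiplication by $\zeta_i$ is uniformly bounded for $\|\cdot\|_{t,j}$.

The space $\mathcal X^t=\mathcal X^t_p\subset\mathcal D'(\Omega)$ is the Krylov–Lototsky space $H^t_{p,n-tp}(\Omega)$. We use the following known facts.

* The spaces $\mathcal X^t_p$ form a complex interpolation scale in $t$, contain $C_c^\infty(\Omega)$ densely, and have duals $\mathcal X^{-t}_{p'}$ [Lo].
* The spaces $\widetilde H^{t,p}(\Omega)$ form a complex interpolation scale in $t$, contain $C_c^\infty(\Omega)$ densely, and have duals $H^{-t,p'}(\Omega)$. They coincide with $H^{t,p}(\Omega)$ for $-1/p'<t<1/p$. The density and duality statements also hold for $B^t_{p,p}$. Real interpolation in $t$ of the supported or restricted spaces gives the corresponding Besov spaces [JK, T].

These facts imply
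$$\mathcal X^t=\widetilde H^{t,p}(\Omega)\quad(t>-1/p'),\qquad\mathcal X^t=H^{t,p}(\Omega)\quad(t<1/p). \tag{10}$$
Indeed, for an integer $t\ge0$ and $u\in C_c^\infty(\Omega)$, Hardy's inequality gives
$$\|u\|_{\mathcal X^t}\approx\sum_{|\alpha|\le t}\|\delta^{|\alpha|-t}\partial^\alpha u\|_{L^p}\approx\|u\|_{H^{t,p}} .$$
Interpolation gives the first identity for $t\ge0$, and duality gives the second for $t\le0$. The coincidence for $-1/p'<t<1/p$ gives the remaining cases.

For $t>0$ and $u$ supported in $\overline\Omega$, (10) and real interpolation yield
$$\|\delta^{-t}u\|_{L^p(\Omega)}\lesssim\|u\|_{H^{t,p}},\qquad\big\|\big(2^{jt}\|u\|_{L^p(\Omega_j)}\big)_j\big\|_{\ell^q}\lesssim\|u\|_{B^t_{p,q}}. \tag{11}$$

For the rest of this section, assume that $S(p,a)$ and $S(p',b)$ hold with $a+b>2s$. Put
$$E_{jk}=\begin{cases}2^{-2sk-(j-k)a},&j\ge k,\\ 2^{-2sj-(k-j)b},&j\le k.\end{cases}$$
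Changing an index by $1$ changes $E_{jk}$ by a bounded factor.

**Lemma 10.** $\|1_{\Omega_j}G1_{\Omega_k}\|_{L^p\to L^p}\lesssim E_{jk}$.

*Proof.* Let $l_0=\min\{j,k\}$. Pairs $(x,y)\in\Omega_j\times\Omega_k$ with $|x-y|\le2^{-l_0-2}$ exist only if $|j-k|\le1$. Since $G(x,y)\le I(x-y)$, Young's inequality bounds their contribution by $C2^{-2sl_0}\approx E_{jk}$.

Every other pair satisfies $r/2<|x-y|\le r$ for some $r=2^{-l}$ with $0\le l\le l_0+1$. For such a pair, $\delta(x),\delta(y)\le2r$. Let $\{\xi_i\}$ be a maximal $r$-separated subset of $\partial\Omega$, and put $B_i=B(\xi_i,5r)$. These balls have bounded overlap, and one of them contains both $x$ and $y$. By (G3),
$$G(x,y)\lesssim r^{2s-n}\sum_i\frac{(g1_{B_i})(x)\,(g1_{B_i})(y)}{m(\xi_i,r)^2}.$$
By Hölder's inequality and bounded overlap, this part of the operator has norm at most
$$Cr^{2s-n}\sup_i\frac{\|g\|_{L^p(B_i\cap\Omega_j)}\,\|g\|_{L^{p'}(B_i\cap\Omega_k)}}{m(\xi_i,r)^2}\lesssim2^{-ja-kb}\,2^{l(a+b-2s)} .$$
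Since $a+b>2s$, the sum over $l\le l_0+1$ is $\lesssim E_{jk}$. ∎

**Lemma 11.** For every $t\in\mathbb R$ and every Schwartz function $f$,
$$\|\tilde\zeta_jG(\tilde\zeta_kf)\|_{t,j}\lesssim E_{jk}\|f\|_{t-2s,k}.$$

*Proof.* As in [MY], we use the positivity of the $s$-harmonic remainders. Fix $c>0$ such that $\delta\ge4c2^{-j}$ on $\operatorname{supp}\tilde\zeta_j$ for all $j$. Take $\eta\in C_c^\infty(B(0,2c))$ with $\eta=1$ on $B(0,c)$. Set
$$J_j(x)=I(x)\eta(2^jx),\qquad R_j(x,y)=G(x,y)-J_j(x-y).$$
We claim that
$$|\partial_x^\alpha R_j(x,y)|\lesssim2^{j|\alpha|}G(x,y)\qquad(x\in\operatorname{supp}\tilde\zeta_j,\ y\in\Omega). \tag{12}$$
By (G3), $G(x,y)\approx I(x-y)$ when $|x-y|\le2c2^{-j}$. If $|x-y|\ge c2^{-j-1}$, apply (G4) to $G(\cdot,y)$ and differentiate $J_j$ directly. If $|x-y|<c2^{-j-1}$, then $-R_j(\cdot,y)=I(\cdot-y)-G(\cdot,y)$ near $x$, and (G4) applies to this function. This proves (12).

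Suppose first that $t\ge2s$. Use (12) for all $\alpha$ up to an integer order at least $t$. With Lemma 10, it gives
$$\|\tilde\zeta_jR_j(\tilde\zeta_kf)\|_{t,j}\lesssim\big\|G|\tilde\zeta_kf|\big\|_{L^p(\operatorname{supp}\tilde\zeta_j)}\lesssim E_{jk}\|f\|_{L^p}\le E_{jk}\|f\|_{t-2s,k}.$$

The term $\tilde\zeta_j\,(J_j*(\tilde\zeta_kf))$ vanishes unless $|j-k|\le C$. We have
$$\widehat J_j(\xi)=2^{-2sj}\widehat J_0(2^{-j}\xi),\qquad|\partial^\alpha\widehat J_0(\xi)|\lesssim(1+|\xi|)^{-2s-|\alpha|}.$$
By Mikhlin's theorem, the $\|\cdot\|_{t,j}$ norm of this term is $\lesssim2^{-2sj}\|f\|_{t-2s,k}$. This proves the lemma for $t\ge2s$.

The hypotheses and $E_{jk}$ are invariant under the exchange $(p,a,j)\leftrightarrow(p',b,k)$, and $G$ is symmetric. So duality gives the lemma for $t\le0$. Complex interpolation gives it for $0<t<2s$, with constants uniform in $j,k$ by rescaling. ∎

For $f\in C_c^\infty(\Omega)$ write
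$$Gf=\sum_{\nu\in\mathbb Z}G_\nu f,\qquad G_\nu f=\sum_k\zeta_{k+\nu}\,G(\zeta_kf).$$
Apply Lemma 11 to $\zeta_kf$ with $j=k+\nu$, multiply by $2^{jt}$, and take the $\ell^p$ norm in $k$. For every real $t$ we obtain
$$\|G_\nu f\|_{\mathcal X^t}\lesssim\min\big\{2^{\nu(t-a)},\,2^{\nu(t-2s+b)}\big\}\,\|f\|_{\mathcal X^{t-2s}}. \tag{13}$$

## 6. Proofs of the regularity results

### Proof of Theorem 1

By Mikhlin's theorem and interpolation, $L:\widetilde V^t(\Omega)\to V^{t-2s}(\Omega)$ is always bounded.

*Sufficiency.* Assume (3). Choose $a\in(t,\tau(p))$ and $b\in(2s-t,\tau(p'))$. Then $a+b>2s$, and the right side of (13) is summable in ν.

By the upper bound in (5), $t>-1/p'$ and $t-2s<1/p$. Hence (10) applies, and $G$ extends from $C_c^\infty(\Omega)$ to a bounded operator
$$G:H^{t-2s,p}(\Omega)\to\widetilde H^{t,p}(\Omega).$$
By density, $LGf=f$ in Ω for every $f\in H^{t-2s,p}(\Omega)$. So $L$ is onto.

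The adjoint of this map $L$ is $L:\widetilde H^{2s-t,p'}(\Omega)\to H^{-t,p'}(\Omega)$. The pair $(2s-t,p')$ also satisfies (3), so the adjoint is onto. Therefore $L$ is injective.

For fixed $p$ the solution spaces are nested, so the inverses for different $t$ are consistent. The interval (3) contains some $t_0\le2s$, and $L^p(\Omega)\subset H^{t_0-2s,p}(\Omega)$. By approximation, the inverses agree with the Green integral on $L^p(\Omega)$.

Real interpolation gives $G:B^{t-2s}_{p,q}(\Omega)\to\widetilde B^t_{p,q}(\Omega)$. Uniqueness in this class follows from $\widetilde B^t_{p,q}(\Omega)\subset\widetilde H^{t-\varepsilon,p}(\Omega)$.

*Necessity.* Let $V^t$ be $H^{t,p}$ or $B^t_{p,p}$. Suppose that the map is an isomorphism and that $t\ge\tau(p)$. Then $t>0$.

Pick $t_0$ in the nonempty interval (3). Since $\widetilde V^t(\Omega)\subset\widetilde H^{t_0,p}(\Omega)$, uniqueness at level $t_0$ shows that the inverse equals $G$ on $C_c^\infty(\Omega)$.

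For every real σ,
$$\|f_{\xi,r}\|_{V^\sigma(\Omega)}\lesssim r^{n/p-\sigma}.$$
For $H^{\sigma,p}$ this follows by scaling if $\sigma\ge0$, and from (10) if $\sigma<0$. For $B^\sigma_{p,p}$ it follows by interpolation. By (11),
$$\|\delta^{-t}Gf_{\xi,r}\|_{L^p(\Omega)}\lesssim\|Gf_{\xi,r}\|_{V^t}\lesssim r^{n/p+2s-t}.$$
Lemma 9 gives $t<\tau(p)$, a contradiction. Hence $t<\tau(p)$. The same argument applied to the adjoint gives $2s-t<\tau(p')$. ∎

### Proof of Theorem 3

Put $a=s+1/p$. Then $S(p,a)$ holds. For $p\le p_\Omega$ this is (4). For convex domains it follows from $S(\infty,s)$ and $|\Sigma_h(\xi,r)|\lesssim r^{n-1}h$.

By (8), choose $b<\tau(p')$ with $a+b>2s$. Take $\varepsilon\in(0,s)$ so small that $t=a-\varepsilon$ satisfies (3). Put
$$N_\pm(f)=\|f\|_{H^{a\pm\varepsilon-2s,p}(\Omega)} .$$
For $f\in C_c^\infty(\Omega)$ and any $M\in\mathbb Z$, (10) and (13) give
$$\Big\|\sum_{\nu>M}G_\nu f\Big\|_{H^{a-\varepsilon,p}}\lesssim2^{-M\varepsilon}N_-(f),\qquad\Big\|\sum_{\nu\le M}G_\nu f\Big\|_{H^{a+\varepsilon,p}}\lesssim2^{M\varepsilon}N_+(f).$$
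We optimize in $M$, as in Bourgain's interpolation argument. The $K$-functional of the couple $(H^{a-\varepsilon,p},H^{a+\varepsilon,p})$ then satisfies $K(\lambda,Gf)\lesssim(\lambda N_-(f)N_+(f))^{1/2}$ for all $\lambda>0$. That is,
$$\|Gf\|_{B^a_{p,\infty}}\lesssim N_-(f)^{1/2}N_+(f)^{1/2}.$$
By density this holds for all $f\in H^{a+\varepsilon-2s,p}(\Omega)$.

By the $J$-method [BL, Chapter 3], every $f\in B^{a-2s}_{p,1}(\Omega)$ is a sum $\sum f_i$, convergent in $H^{a-\varepsilon-2s,p}(\Omega)$, with
$$\sum_iN_-(f_i)^{1/2}N_+(f_i)^{1/2}\lesssim\|f\|_{B^{a-2s}_{p,1}(\Omega)} .$$
This proves the bound.

Finally, let Ω and $p$ be arbitrary. By (G3), $G1\gtrsim g$. If $G1\in B^a_{p,q}$ with $q<\infty$, then (11) gives $2^{ja}\|g\|_{L^p(\Omega_j)}\to0$. Hence $\|g\|_{L^p(\{\delta<h\})}=o(h^a)$. This contradicts the lower bound in Theorem 2. ∎

### Proof of Corollary 4

Necessity follows from (11) and Lemma 9, since $\|f_{\xi,r}\|_{L^q}\lesssim r^{n/q}=r^{n/p+2s-t}$.

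For sufficiency, let $t<\tau(p)$. If $t=2s$, then $q\ge p$ and (3) holds, so Theorem 1 applies. Assume from now on that $t<2s$.

Suppose first that $\frac1p=\frac1q-\frac{2s-t}n$. For $\ell\in[q,p]$ put $t_\ell=2s-n/q+n/\ell$. The sets
$$\{\ell:t_\ell<\tau(\ell)\}\ni p,\qquad\{\ell:t_\ell>2s-\tau(\ell')\}\ni q$$
are relatively open, and by (8) they cover $[q,p]$. By connectedness they share a point $\ell\in(q,p)$. Theorem 1 and the Sobolev embeddings give
$$L^q(\Omega)\subset H^{t_\ell-2s,\ell}(\Omega)\xrightarrow{\ G\ }H^{t_\ell,\ell}\subset H^{t,p}\cap B^t_{p,p}.$$
By density of $C_c^\infty(\Omega)$ in $L^q(\Omega)$, this map is the Green integral.

In the general case define $q_0$ by $\frac1{q_0}=\frac1p+\frac{2s-t}n$, so that $q_0\le q$. If $q_0>1$, use $L^q(\Omega)\subset L^{q_0}(\Omega)$. Otherwise
$$t\le2s-n/p'<2s/p<\tau(p).$$
Choose $q_1\in(1,\min\{p,q\})$ so close to $1$ that $t_1=2s-n/q_1+n/p<\tau(p)$. Then $t<t_1<2s$, and the case already proved, applied to $(t_1,p,q_1)$, gives the result. ∎

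### Proof of Corollary 5

(a) By Section 2, every $\beta\in(0,s)$ is a decay exponent. Letting $\beta\to s$ in (5) gives $\tau(p)=s+1/p$ for all $p$. Now apply Theorem 1.

(b) For $p\le2$ we have $\tau_\Omega(p)=s+1/p$ on every domain. For $p>2$, (5) with $\beta>\beta_*$ gives $\tau_\Omega(p)>\tau_*(p)$. By Theorem 1, it remains to prove that
$$\inf_\Omega\tau_\Omega(p)=\tau_*(p)\qquad(p>2).$$

Define $P_0>2$ by $\tau_*(P_0)=s$. Thus $P_0=4$ if $n=2$ and $s>\frac12$, and $P_0=2+1/s$ otherwise. By [MY, Theorem 1.9] with $t=s$, for each $P>P_0$ there is a bounded Lipschitz domain $\Omega_P$ on which $G1\notin W^{s,P}$. Corollary 4 then gives $\tau_{\Omega_P}(P)\le s$.

The function $d_P(\theta)=\tau_{\Omega_P}(1/\theta)-\tau_*(1/\theta)$ is nonnegative and concave on $(0,\frac12]$. Hence
$$\sup d_P\le\frac{d_P(1/P)}{2\min\{\frac1P,\frac12-\frac1P\}}\le\frac{s-\tau_*(P)}{2\min\{\frac1P,\frac12-\frac1P\}} .$$
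The right side tends to $0$ as $P\downarrow P_0$. ∎
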